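\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\balpha}{\bm{\alpha}}
\newcommand{\bbeta}{\bm{\beta}}
\newcommand{\Kl}{\operatorname{Kl}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\pD}[1]{{}^{\mathrm p}D^{\le #1}}
\newcommand{\ov}{\overline}

\title[Optimal bounds for bilinear forms in function fields]{Optimal bounds for bilinear forms with Kloosterman and Gauss sums in function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
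\keywords{function field, bilinear form, Kloosterman sum, Gauss sum, perverse sheaf}
\subjclass[2020]{11T23, 11L05, 14F20}

\begin{document}

\begin{abstract}
We consider bilinear forms of Kloosterman sums modulo $F\in\F_q[T]$, with arbitrary weights on two arbitrary intervals of sizes $M,N\le|F|$. For fixed $q$, large in terms of $\epsilon$, we show that such a form has norm $O_q(|F|^{1/2+\epsilon}(M+N)^{1/2})$. Apart from the $\epsilon$ this is best possible for all $M$ and $N$, and in the P\'olya--Vinogradov range it saves $|F|^{1/4-\epsilon}$. The result covers square-free moduli in every characteristic, cube-free moduli in every odd characteristic, and all moduli in large characteristic. We obtain bounds of the same strength for hyper-Kloosterman sums, Kloosterman fractions and quadratic Gauss sums.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A number of problems about moments of $L$-functions (see \cite{BFKMM,BM,KMS1}) lead to the sums
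\[
\mathop{\sum_{s\le M}\sum_{t\le N}}_{(s,t,c)=1}\alpha_s\beta_t\,S(s,t;c),\qquad M,N\le c,
\]
where $S(s,t;c)$ is the classical Kloosterman sum and nothing is known about the weights. The Weil bound and Parseval's identity give the estimate $\|\balpha\|_2\|\bbeta\|_2\,c^{o(1)}\min\{(cMN)^{1/2},c\}$. If the Kloosterman sums behaved like the entries of a random matrix, the truth would be
\begin{equation}\label{eq:expected}
\|\balpha\|_2\|\bbeta\|_2\,c^{1/2+o(1)}(M+N)^{1/2}.
\end{equation}
In the P\'olya--Vinogradov range $M=N=c^{1/2}$ this would save $c^{1/4}$.

The known savings are much smaller. Kowalski, Michel and Sawin \cite{KMS1} saved $c^{1/64}$ for prime $c$, and Blomer and Mili\'cevi\'c \cite{BM} treated moduli with a suitable factorization. Following work of Mili\'cevi\'c, Qin and Wu \cite{MQW} and of Pascadi \cite{Pas}, Blomer and Pascadi \cite{BP} saved $c^{1/32}$ for all $c$. For prime $c$, non-trivial bounds are available down to $M=N>c^{3/8+\epsilon}$, see \cite{KMS2,FKMS}.

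Over $\F_q[T]$ the problem was taken up by Macourt and Shparlinski \cite{MS} and by Bagshaw \cite{Bag}. Their bounds for Kloosterman sums allow a weight on only one variable, while \cite{Bag} allows two weights for Gauss sums. For large fixed $q$, Sawin and Shusterman \cite{SS} have obtained nearly square-root cancellation in short sums of trace functions to square-free moduli. Through the Cauchy--Schwarz inequality this gives, for irreducible moduli and $M=N$, half of the saving in the exponent that \eqref{eq:expected} predicts.

Here we prove the analogue of \eqref{eq:expected} itself, for large fixed $q$, with no condition on the weights or on the positions and sizes of the intervals. Our bounds lose a factor $C^{\deg F}$, as do those of \cite{SS}, and so they say nothing for small $q$. For moduli with a prime factor of multiplicity above $(p+1)/2$, where $p$ is the characteristic, we also lose $|F|^{1/p}$.

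We write the bilinear form as a Fourier transform between two algebraic varieties. As in \cite{BP,Pas,Shk} we control its norm by traces of powers, but here the power tends to infinity. This reduces the problem to the vanishing of certain cohomology groups, in which arbitrary sheaves stand in for the weights. The vanishing holds when the cone over one variety meets the conormal spaces of the other in small dimension. Our varieties need not have this property. The main point is that if one variable is confined to a subvariety, then the property can fail only when the other lies in a subvariety of \emph{strictly smaller} dimension. We can therefore descend, passing back and forth between the two variables. The arithmetic input is a bound for the dimension of the set of solutions to a congruence $h^it^j\equiv b \pmod F$, which is given in Section~\ref{sec:congruences}.

A standard evaluation of Kloosterman sums to powerful moduli is proved in Appendix~\ref{app:stationary}, in the form that we need.

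\section{Notation}

\subsection{General notation}
The main symbols are listed in Appendix~\ref{app:guide}. Let $q$ be a power of a prime $p$ and let $\F$ be an algebraic closure of $\F_q$. Throughout, $F\in\F_q[T]$ has degree $r\ge1$, we put $|F|=q^r$, and $a\in\F_q[T]$ is coprime to $F$. A bar denotes an inverse to the modulus at hand. For integers $1\le m,n\le r$ and any $s_0,t_0\in\F_q[T]$ we consider the intervals
\begin{equation}\label{eq:intervals}
\cI_m=\{s_0+s:\deg s<m\},\qquad \cI_n=\{t_0+t:\deg t<n\}
\end{equation}
in $\F_q[T]$. They carry complex weights $\balpha=(\alpha_s)_{s\in\cI_m}$ and $\bbeta=(\beta_t)_{t\in\cI_n}$.

For an integer $k\ge2$ we set
\begin{equation}\label{eq:rho}
\rho_k=\rho_k(F)=\begin{cases}0,&\text{if each root of $F$ in $\F$ has multiplicity}<1+p/k,\\ k/(2p),&\text{otherwise.}\end{cases}
\end{equation}
Thus $\rho_k=0$ for square-free $F$. We always have $\rho_2\le 1/p$, and $\rho_2=0$ if $p$ is odd and $F$ is cube-free.

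\subsection{The residue ring as a variety}
Let $R=\F[T]/\langle F\rangle$. We view $R$ as an affine space of dimension $r$ defined over $\F_q$, so that $R(\F_q)=\F_q[T]/\langle F\rangle$. Let $\cP_j$ be the space of polynomials in $\F[T]$ of degree less than $j$. The invertible elements of $\cI_m$ and $\cI_n$ are the $\F_q$-points of
\[
U=(s_0+\cP_m)\cap R^\times\qquad\text{and}\qquad V=(t_0+\cP_n)\cap R^\times .
\]
Varieties may be reducible. Dimensions, sheaves and cohomology are always taken over $\F$, and the empty set has dimension $-\infty$.

\subsection{Additive characters}
For $x\in R$ let $\lambda(x)$ be the coefficient of $T^{-1}$ in the expansion of $x/F$ in powers of $1/T$. Put $\psi(z)=\exp(2\pi i\operatorname{Tr}_{\F_q/\F_p}(z)/p)$, and $e_F(x)=\psi(\lambda(x))$ for $x\in R(\F_q)$. The pairing $\lambda(xy)$ on $R$ is non-degenerate. Since $\lambda$ vanishes on $\cP_{r-1}$, a dimension count gives
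\begin{equation}\label{eq:dual}
\cP_j^\perp=\cP_{r-j}\qquad(0\le j\le r).
\end{equation}

\section{Main results}

In this section the intervals \eqref{eq:intervals} and their weights are arbitrary.

\subsection{Bilinear forms with Kloosterman sums}
Let
\[
K_F(s,t)=\sum_{x\in R^\times(\F_q)}e_F(sx+t\ov x),
\]
and consider the \emph{Type-II} sum
\[
\mathcal K_{F,a}(\balpha,\bbeta;\cI_m,\cI_n)=\mathop{\sum_{s\in\cI_m}\sum_{t\in\cI_n}}_{(s,t,F)=1}\alpha_s\beta_tK_F(s,at).
\]
The trivial bound for it is
\begin{equation}\label{eq:trivial}
\|\balpha\|_2\|\bbeta\|_2\,q^{o(r)}\min\{q^{(r+m+n)/2},q^r\}.
\end{equation}

\begin{thm}\label{thm:main}
Suppose that $q$ is odd or that $F$ is square-free. Then
\[
|\mathcal K_{F,a}(\balpha,\bbeta;\cI_m,\cI_n)|\le 130^r\,q^{(r+\max\{m,n\}+3)/2+\rho_2r}\,\|\balpha\|_2\|\bbeta\|_2 .
\]
\end{thm}

With $\epsilon=\log_q130+\rho_2$, $M=q^m$ and $N=q^n$, the right side is at most
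\[
q^{3/2}\,|F|^{1/2+\epsilon}(M+N)^{1/2}\|\balpha\|_2\|\bbeta\|_2,
\]
which is the analogue of \eqref{eq:expected}. It improves on \eqref{eq:trivial} whenever $m$ and $n$ lie between $2\epsilon r+3$ and $(1-2\epsilon)r-3$. For this range to be non-empty we need $q>130^4$. We have not tried to optimize the constant.

When $m=n=r/2$ we save $q^{(1/4-\epsilon)r}$, up to a constant. For comparison, \cite{Bag} saves $q^{r/8}$ for every $q$, provided that $\beta_t=1$ for all $t$. For irreducible $F$, applying \cite[Theorem~1.3]{SS} to a product of two Kloosterman sums leads to the bound $O_q(C^rq^{r/2}(q^{m/2}+q^{m/4+n/2}))$ for the norm. This saves almost $q^{r/8}$ when $q$ is large.

\begin{rem}
The factor $q^{(r+\max\{m,n\})/2}$ cannot be lowered. By orthogonality, the mean of $|K_F(1,u)|^2$ over invertible $u$ is
\[
q^r\prod_{P\|F}\left(1-\frac1{|P|^2-|P|}\right)\gg q^r.
\]
Fix an invertible $t\in\cI_n$ and average over $a$. We see that for some $a$, the column indexed by $t$ alone has squared norm $\gg q^r\,\#U(\F_q)$. The same applies to rows.
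\end{rem}

We deduce Theorem~\ref{thm:main} from a result on hyper-Kloosterman sums. Let $k\ge2$ and let $\chi_1,\dots,\chi_k$ be multiplicative characters modulo the product of the distinct primes dividing $F$. For invertible $u$ put
\[
\Kl_k(u)=q^{-(k-1)r/2}\sum_{\substack{x_1,\dots,x_k\in R^\times(\F_q)\\x_1\cdots x_k=u}}\chi_1(x_1)\cdots\chi_k(x_k)\,e_F(x_1+\dots+x_k).
\]
This includes Sali\'e sums. Let $C_k=2(k+2)^{k+1}$, so that $C_2=128$.

\begin{thm}\label{thm:hyper}
Suppose that $p\nmid k$ or that $F$ is square-free. Then
\[
\Big|\mathop{\sum_{s\in\cI_m}\sum_{t\in\cI_n}}_{(st,F)=1}\alpha_s\beta_t\Kl_k(ast)\Big|\le C_k^r\,q^{(\max\{m,n\}+3)/2+\rho_kr}\,\|\balpha\|_2\|\bbeta\|_2 .
\]
\end{thm}

The method also applies to the sums of Kloosterman fractions studied in \cite{Bag2}.

\begin{thm}\label{thm:fractions}
For any $q$ and $F$,
\[
\Big|\mathop{\sum_{s\in\cI_m}\sum_{t\in\cI_n}}_{(st,F)=1}\alpha_s\beta_t\,e_F(a\,\ov{st})\Big|\le 128^r\,q^{(\max\{m,n\}+3)/2+\rho_2r}\,\|\balpha\|_2\|\bbeta\|_2 .
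\]
\end{thm}

Since both weights are arbitrary, Theorem~\ref{thm:main} gives an incidence bound for modular hyperbolas and arbitrary sets.

\begin{cor}\label{cor:hyperbola}
Let $F$ be irreducible, $1\le n<r$ and $\mathcal A,\mathcal B\subseteq R(\F_q)$. The number $J$ of solutions to
\[
(x+u)(y+v)\equiv a\pmod F,\qquad x\in\mathcal A,\ y\in\mathcal B,\ \deg u,\deg v<n,
\]
satisfies
\[
\big|J-q^{2n-r}(1-q^{-r})\,\#\mathcal A\,\#\mathcal B\big|\le130^rq^{3(n+1)/2}(\#\mathcal A\,\#\mathcal B)^{1/2}.
\]
\end{cor}

The trivial bound is $q^{2n}(\#\mathcal A\,\#\mathcal B)^{1/2}$. So, up to the factor $130^rq^{3/2}$, we save the square root of the size of the interval. Modulo a prime integer, bounds of this kind with a small power saving come from growth in $\mathrm{SL}_2$, see \cite{Shk}.

\subsection{Bilinear forms with Gauss sums}
Let
\[
G_F(s,t)=\sum_{x\in R(\F_q)}e_F(sx+tx^2).
\]
For odd $q$ and invertible $t$ this has absolute value $q^{r/2}$.

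\begin{thm}\label{thm:gauss}
Let $q$ be odd and let $F$ be square-free. Then
\[
\Big|\sum_{s\in\cI_m}\sum_{\substack{t\in\cI_n\\(t,F)=1}}\alpha_s\beta_tG_F(s,at)\Big|\le130^r\,q^{(r+\max\{m,n\}+3)/2}\,\|\balpha\|_2\|\bbeta\|_2 .
\]
\end{thm}

A single row or column again shows that this is optimal up to the factor $130^rq^{3/2}$. When $m=n=r/2$ and $q$ is large it saves almost $q^{r/4}$. The bounds of \cite{Bag}, which hold for irreducible $F$ and all odd $q$, save $q^{3r/32}$ in this range.

\section{Preliminaries}

\subsection{A cohomological exponent}
Fix a prime $\ell\ne p$ and identify $\ov{\mathbb Q}_\ell$ with $\mathbb C$. By a complex we mean a bounded constructible complex of $\ov{\mathbb Q}_\ell$-sheaves. All functors are derived, and we ignore Tate twists. For a regular function $f$, let $\cL(f)$ be the Artin--Schreier sheaf attached to $\psi(f)$. We write $A\in\pD c(X)$ if $\dim\operatorname{supp}\mathcal H^i(A)\le c-i$ for all $i$. This class is closed under extensions, and we use the following facts from \cite{BBD}.
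\begin{itemize}
\item[(P1)] If the fibres of $f$ have dimension at most $d$, then $f^*$ and $f_!$ send $\pD c$ to $\pD{c+d}$ \cite[4.2.4]{BBD}.
\item[(P2)] If $f$ is affine, then $f_*$ preserves $\pD c$. This is Artin's theorem \cite[4.1.1]{BBD}.
\item[(P3)] We have $A\in\pD c(X)$ if and only if $H^i_c(X,A\otimes B)=0$ for all $i>c$ and all $B\in\pD0(X)$.
\end{itemize}
To see (P3), note that $H^i_c(X,A\otimes B)$ is dual to $\operatorname{Hom}(A,(DB)[-i])$, and that Verdier duality $D$ exchanges $\pD0$ and ${}^{\mathrm p}D^{\ge0}$.

Let $E$ be a finite-dimensional vector space with a non-degenerate symmetric bilinear form $\langle\,,\rangle$, both defined over $\F_q$. An \emph{$E$-variety} is a variety with a quasi-finite morphism to $E$. Inside $\langle\,,\rangle$ we do not distinguish a point from its image. For $E$-varieties $X$ and $Y$, let $\kappa(X,Y)$ be the infimum of the integers $c$ such that
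\[
H^i_c\big(X\times Y,(A\boxtimes B)\otimes\cL(\pm\langle x,y\rangle)\big)=0
\]
for both signs, all $i>c$, all $A\in\pD0(X)$ and all $B\in\pD0(Y)$.

Clearly $\kappa$ is symmetric. Restriction and extension by zero preserve $\pD0$. Hence $\kappa$ does not increase when $X$ or $Y$ is replaced by a locally closed subvariety, and excision gives
\begin{equation}\label{eq:split}
\kappa(X,Y)\le\max\{\kappa(X,Y_1),\kappa(X,Y\setminus Y_1)\}
\end{equation}
for closed $Y_1\subseteq Y$. Put
\[
\Phi^\pm_{X,Y}(A)=\mathrm{pr}_{Y!}\big(\mathrm{pr}_X^*A\otimes\cL(\pm\langle x,y\rangle)\big).
\]
By (P3) and the projection formula,
\begin{equation}\label{eq:amplitude}
\kappa(X,Y)\le c\iff\text{both }\Phi^\pm_{X,Y}\text{ send }\pD0(X)\text{ to }\pD c(Y).
\end{equation}

\subsection{From the exponent to bilinear forms}
Let $k\ge2$. We call an $E$-variety \emph{$k$-presentable} if over $\F$ it can be written as $W\setminus(W_1\cup\dots\cup W_r)$, where $W,W_1,\dots,W_r$ are closed, possibly empty, subsets of an affine space, in such a way that
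\begin{itemize}
\item the map to $E$ is affine-linear;
\item $W$, and every non-empty intersection of $W$ with some of the $W_l$, is cut out in an affine subspace of some dimension $N_1$ by $N_2$ equations of degree at most $k$, where $N_1+N_2\le(k+1)r$.
\end{itemize}

\begin{lem}\label{lem:norm}
Let $X$ and $Y$ be $k$-presentable $E$-varieties defined over $\F_q$. Then the matrix $\cM=(\psi(\langle x,y\rangle))$, indexed by $X(\F_q)\times Y(\F_q)$, has operator norm at most $C_k^r\,q^{\kappa(X,Y)/2}$.
\end{lem}

\begin{proof}
Let $\kappa=\kappa(X,Y)$, $j\ge1$ and $x_0\in X(\F_q)$. The diagonal entry of $(\cM\cM^*)^j$ at $x_0$ is the sum of $\psi(f)$ over the $\F_q$-points of $Y^j\times X^{j-1}$, where
\[
f=\sum_{l=1}^j\big(\langle x_{l-1},y_l\rangle-\langle x_l,y_l\rangle\big),\qquad x_j=x_0 .
\]
Let $\delta_{x_0}$ be the skyscraper sheaf at $x_0$. By proper base change, the complex $R\Gamma_c(Y^j\times X^{j-1},\cL(f))$ is the stalk at $x_0$ of $(\Phi^-_{Y,X}\Phi^+_{X,Y})^j\delta_{x_0}$. By \eqref{eq:amplitude} and the symmetry of $\kappa$, it vanishes in degrees above $2j\kappa$. Deligne's theorem \cite[3.3.1]{Del} says that $H^i_c$ has weights at most $i$, so every Frobenius eigenvalue has absolute value at most $q^{j\kappa}$.

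Next we count the eigenvalues. By repeated excision, the sum of the compactly supported Betti numbers of $\cL(f)$ on $Y^j\times X^{j-1}$ is at most the total of these sums over $2^{(2j-1)r}$ closed varieties, each of them a product of $2j-1$ intersections as in the definition above. Katz \cite[Theorem~12]{Katz} bounds such a sum by $3(k+2)^{N_1+N_2}$ for a subvariety of $\A^{N_1}$ given by $N_2$ equations, if these equations and $f$ have degree at most $k$. So there are at most $3C_k^{(2j-1)r}$ eigenvalues. The trace formula now gives
\[
\|\cM\|^{2j}\le\operatorname{Tr}(\cM\cM^*)^j\le3\,\#X(\F_q)\,C_k^{(2j-1)r}q^{j\kappa}.
\]
Take $2j$-th roots and let $j\to\infty$.
\end{proof}

\subsection{Transversality}
For a smooth $E$-variety $Y$ and $y\in Y$, let $N_y\subseteq E$ be the orthogonal complement of the image of the tangent space $T_yY$. The proof of the next lemma adapts the classical use of Artin's theorem to show that Radon transforms preserve perversity, see \cite{Bry,Katz93}.

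\begin{lem}\label{lem:transverse}
Let $X$ be an $E$-variety whose image lies in a closed cone $C\subseteq E$, and let $Y$ be a smooth $E$-variety of pure dimension $d$. If $\Delta\ge0$ is an integer with $\dim(C\cap N_y)\le\Delta$ for all $y\in Y$, then
\[
\kappa(X,Y)\le d+\Delta+1 .
\]
\end{lem}

\begin{proof}
We verify \eqref{eq:amplitude}. Let $A\in\pD0(X)$. By (P1) we may push $A$ forward with compact supports, and so assume that $A\in\pD0(E)$ is supported on $C$.

Let $\PP$ be the projective closure of $E\times\A^1$, with coordinates $(x:z:w)$ and affine part $w\ne0$. Let $A'\in\pD1(\PP)$ be the extension by zero of $A\boxtimes\cL(\pm z)$. By the K\"unneth formula, $R\Gamma(\PP,A')=0$. Let $K\in\pD{d+1}(\PP\times Y)$ be the pull-back of $A'$, and let $\pi$ be the projection to $Y$. Then $\pi_*K=0$.

Let $\iota\colon Q\to\PP\times Y$ be the family of hyperplanes $z=\langle x,y\rangle$, and let $u$ be the inclusion of its complement. Let $\Sigma\subseteq Q$ be the closed subset on which $x\in N_y$, and put $Q^\circ=Q\setminus\Sigma$. For a complex $B$ on $Q$, write $\Gamma(B)$, $\Gamma^\circ(B)$ and $\Gamma^\Sigma(B)$ for the compactly supported push-forwards to $Y$ of its restrictions to $Q$, $Q^\circ$ and $\Sigma$. They form a triangle
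\begin{equation}\label{eq:triangle}
\Gamma^\circ(B)\to\Gamma(B)\to\Gamma^\Sigma(B)\to .
\end{equation}
We have $\Gamma(\iota^*K)=\Phi^\pm_{X,Y}(A)$, so this is the complex to be bounded.

Both $u$ and $\pi u$ are affine. The triangle $\iota_*\iota^!K\to K\to u_*u^*K\to$ and (P2) therefore give
\begin{equation}\label{eq:shriek}
\iota^!K\in\pD{d+2}(Q),\qquad\Gamma(\iota^!K)=(\pi u)_*u^*K[-1]\in\pD{d+2}(Y).
\end{equation}
The complexes $\iota^*K$ and $\iota^!K$ are supported where $x\in C$. This part of $\Sigma$ has fibres of dimension at most $\Delta$ over $Y$. So by (P1),
\begin{equation}\label{eq:sigma}
\Gamma^\Sigma(\iota^!K)\in\pD{d+\Delta+2}(Y),\qquad\Gamma^\Sigma(\iota^*K)\in\pD{d+\Delta+1}(Y).
\end{equation}
From \eqref{eq:triangle}, \eqref{eq:shriek} and \eqref{eq:sigma} we obtain $\Gamma^\circ(\iota^!K)\in\pD{d+\Delta+3}(Y)$.

At a point of $Q^\circ$ the equation of $Q$ has non-zero differential along $Y$. Hence $Q^\circ\to\PP$ is smooth of relative dimension $d-1$, while $\PP\times Y\to\PP$ is smooth of relative dimension $d$. As $K$ is pulled back from $\PP$, it follows that $\iota^*K\cong\iota^!K[2]$ on $Q^\circ$. Thus $\Gamma^\circ(\iota^*K)\in\pD{d+\Delta+1}(Y)$. A second use of \eqref{eq:triangle} and \eqref{eq:sigma} shows the same for $\Gamma(\iota^*K)$.
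\end{proof}

\subsection{Descent}
Let $X$ and $Y$ be smooth equidimensional $E$-varieties with surjective morphisms $X\to U$ and $Y\to V$. For $Z\subseteq U$, let $X_Z$ be its preimage in $X$ and let $C_Z$ be the smallest closed cone containing the image of $X_Z$. We use the same notation for subsets of $V$.

\begin{lem}\label{lem:descent}
Let $\Delta\ge0$ be an integer. Suppose that for every non-empty closed $Z\subseteq U$ there is a closed $Z^\sharp\subseteq V$ such that
\[
\dim Z^\sharp<\dim Z\qquad\text{and}\qquad\dim(C_Z\cap N_y)\le\Delta\quad\text{for all }y\in Y\setminus Y_{Z^\sharp}.
\]
Suppose that the same holds with $(X,U)$ and $(Y,V)$ interchanged. Then
\[
\kappa(X,Y)\le\max\{\dim X,\dim Y\}+\Delta+1 .
\]
\end{lem}

\begin{proof}
We prove this bound for $\kappa(X_Z,Y_{Z'})$, for all closed $Z\subseteq U$ and $Z'\subseteq V$, by induction on $\dim Z+\dim Z'$. It is trivial if either set is empty. By symmetry we may assume that $0\le\dim Z\le\dim Z'$.

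Lemma~\ref{lem:transverse} gives the bound for $\kappa(X_Z,Y\setminus Y_{Z^\sharp})$, and hence for $\kappa(X_Z,Y_{Z'\setminus Z^\sharp})$. Since $\dim(Z'\cap Z^\sharp)<\dim Z\le\dim Z'$, the induction hypothesis gives it for $\kappa(X_Z,Y_{Z'\cap Z^\sharp})$. Now apply \eqref{eq:split}.
\end{proof}

\section{Solutions to modular congruences}\label{sec:congruences}

In this section $F$ and $t_0$ may have coefficients in $\F$. The next lemma is close in spirit to Sawin's calculations of singularities in \cite{Saw1,Saw2}, and a loss of order $1/p$ also occurs in \cite{Saw1}.

\begin{lem}\label{lem:congruence}
Let $1\le i,j\le k$, $1\le n<r$ and $b\in R^\times$. Suppose that $p\nmid i$ or that $F$ is square-free. Then the variety
\[
\{(h,t)\in\cP_{r-n}\times(t_0+\cP_n):h^it^j\equiv b\pmod F\}
\]
has dimension at most $1+2\rho_kr$.
\end{lem}

\begin{proof}
Let $S$ be an irreducible component of positive dimension. An element of $R^\times$ has only finitely many $i$-th roots, so $t$ is not constant on $S$.

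We complete $t_0+\cP_n$ to $\PP^n$ by writing $t=wt_0+t_1$, where $(w:t_1)\in\PP(\F\oplus\cP_n)$. The map from $S$ to $\PP(\cP_{r-n})\times\PP^n$ has finite fibres. Let $S_\infty$ be the intersection of the closure of its image with $w=0$. Since $t$ is not constant, $S_\infty$ is non-empty, and so it has dimension $\dim S-1$. We have to show that $\dim S_\infty\le2\rho_kr$.

Lift $b$ to a polynomial. Let $\gamma$ run over the roots of $F$, with multiplicities $e_\gamma$, and let a dash denote $d/dT$. On $S$ we have
\begin{gather}
h^it^j\in\F b\quad\text{in }R,\label{eq:line}\\
b\,(ih't+jht')\equiv b'ht\pmod{(T-\gamma)^{e_\gamma-1}}.\label{eq:ode}
\end{gather}
These conditions are closed and bihomogeneous, so they hold on $S_\infty$. At a point of $S_\infty$, the polynomials $h$ and $t=t_1$ are non-zero and
\begin{equation}\label{eq:degree}
\deg(ht)\le r-2 .
\end{equation}
We take them to be monic and put $f=h^it^j$. By \eqref{eq:line}, either $(f,F)=1$ or $F\mid f$.

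Suppose that $F\mid f$. Put $\mu_\gamma=\ord_\gamma f$ and $n_\gamma=e_\gamma-\ord_\gamma(ht)$. By \eqref{eq:degree} some $n_\gamma$ is positive. For every such $\gamma$, dividing \eqref{eq:ode} by $bht$ gives
\begin{equation}\label{eq:log}
\ord_\gamma(f'/f-b'/b)\ge n_\gamma-1\ge0 .
\end{equation}
The residue of $f'/f$ at $\gamma$ is $\mu_\gamma$, and $\ord_\gamma(ht)\le e_\gamma-1$. Hence
\begin{equation}\label{eq:mu}
p\mid\mu_\gamma\quad\text{and}\quad e_\gamma\le\mu_\gamma\le k(e_\gamma-1)\qquad\text{whenever }n_\gamma>0 .
\end{equation}

\emph{Case I: $\rho_k=0$.} Here $k(e_\gamma-1)<p$ for all $\gamma$, so \eqref{eq:mu} is impossible and $(f,F)=1$ throughout $S_\infty$. For a fixed $\gamma$, the projective variety $S_\infty$ then lies in the affine open subset $h(\gamma)t(\gamma)\ne0$ of $\PP(\cP_{r-n})\times\PP(\cP_n)$. So it is finite.

\emph{Case II: $\rho_k=k/(2p)$.} Let $\zeta_1,\dots,\zeta_L$ be the distinct roots of $ht$ that are not roots of $F$. We split $S_\infty$ into finitely many pieces by fixing $L$ and the orders of $h$ and $t$ at each $\gamma$ and each $\zeta_l$. Each piece is the image of a reduced locally closed set $\Omega\subseteq\A^L$ of tuples $(\zeta_l)$. As $\deg f\le kr$, it is enough to show that every tangent space of $\Omega$ has dimension at most $(\deg f)/p$.

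Let $m_l=\ord_{\zeta_l}f$. The derivative of $f$ along a tangent vector $(\delta_l)$ is $-f\varphi$, where
\[
\varphi=\sum_{l=1}^L\frac{m_l\delta_l}{T-\zeta_l}.
\]
The kernel of $(\delta_l)\mapsto\varphi$ has dimension at most $\#\{l:p\mid m_l\}\le\sum_lm_l/p$. It remains to bound the dimension of the image by $\sum_\gamma(\ord_\gamma f)/p$.

If $(f,F)=1$, differentiating \eqref{eq:line} along the tangent vector shows that $\varphi\equiv c\pmod F$ for some $c\in\F$. The numerator of $\varphi-c$ has degree at most $L<r$, so $\varphi=c$. Since $\varphi$ vanishes at infinity, $\varphi=0$.

If $F\mid f$, differentiating \eqref{eq:log} along the tangent vector gives $\ord_\gamma\varphi'\ge n_\gamma-1$ whenever $n_\gamma>0$. So the expansion of $\varphi$ modulo $(T-\gamma)^{n_\gamma}$ involves only exponents divisible by $p$. By \eqref{eq:mu}, the number of these exponents is $\lceil n_\gamma/p\rceil\le\mu_\gamma/p$. The expansions together determine $\varphi$, because its numerator has degree less than $L$, while $\sum_{n_\gamma>0}n_\gamma\ge L+2$ by \eqref{eq:degree}. This gives the required bound.
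\end{proof}

We will apply the lemma after removing a common factor. Given $0\ne h\in\cP_{r-n}$, put
\begin{equation}\label{eq:reduce}
D=\gcd(h,F),\qquad h_0=h/D,\qquad F_0=F/D,\qquad r_0=\deg F_0 .
\end{equation}
Then $r_0>n$, $h_0\in\cP_{r_0-n}$, $(h_0,F_0)=1$ and $\rho_k(F_0)r_0\le\rho_k(F)r$.

\section{Proofs of main results}

\subsection{Proof of Theorem \ref{thm:hyper}}\label{sec:hyper}
Write $F=F_1F_2$, where $F_1$ is the product of the primes that divide $F$ exactly once, and put $g=(k-1)\deg F_1$. We work with the $R$-algebra
\[
E=\{(x_1,\dots,x_k)\in R^k:x_1\equiv\dots\equiv x_k\pmod{F_2}\},
\]
and we set
\[
\langle x,y\rangle=\lambda(x_1y_1+\dots+x_ky_k),\qquad\nu(x)=x_1\cdots x_k .
\]
Either $p\nmid k$ or $F_2$ is constant. Hence the pairing is non-degenerate, and $\nu\colon E^\times\to R^\times$ is a smooth surjective homomorphism whose kernel $H$ has dimension $g$.

For $c_1,c_2\in R^\times(\F_q)$, let
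\[
X=\nu^{-1}(c_1U),\qquad Y=\nu^{-1}(c_2V).
\]
They map onto $U$ and $V$ by $s=\nu(x)/c_1$ and $t=\nu(y)/c_2$, and they are smooth of dimensions $m+g$ and $n+g$. They are also $k$-presentable. Indeed, we remove from $\nu^{-1}(c_1(s_0+\cP_m))$ the at most $r$ sets on which $\nu(x)$ vanishes at a given root of $F$. Each non-empty intersection is the preimage under $\nu$ of an affine subspace of $R$, and $\dim E\le kr$.

We claim that
\begin{equation}\label{eq:kappa}
\kappa(X,Y)\le\max\{m,n\}+g+3+2\rho_kr .
\end{equation}
Put $d_0=\lfloor1+2\rho_kr\rfloor$. It is enough to check the hypothesis of Lemma~\ref{lem:descent} with $\Delta=d_0+1$, and by symmetry we need only do so for a non-empty closed $Z\subseteq U$.

The tangent space $T_yY$ consists of the $\delta\in E$ with $t\sum_l\delta_l/y_l\in\cP_n$. By \eqref{eq:dual} and a dimension count,
\[
N_y=\{hty^{-1}:h\in\cP_{r-n}\}.
\]
We are thus led to the variety
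\[
\Lambda=\{(h,y)\in(\cP_{r-n}\setminus\{0\})\times Y:hty^{-1}\in C_Z\}.
\]
To bound its dimension, define for $x\in E$
\[
\varpi(x)=\big(\nu(x)\bmod F_1,\ x_1\bmod F_2\big).
\]
If $z\in\F$ and $x\in X$ lies over $s$, then $\varpi(zx)=(z^kc_1s,z\sigma)$, where $\sigma$ is one of the finitely many $k$-th roots of $c_1s$ modulo $F_2$. So the closure of $\varpi(C_Z)$ has dimension at most $\dim Z+1$.

Consider a fibre of the morphism from $\Lambda$ to this closure given by
\[
(h,y)\mapsto\varpi(hty^{-1})=\big(c_2^{-1}h^kt^{k-1}\bmod F_1,\ hty_1^{-1}\bmod F_2\big).
\]
On the fibre, $D=\gcd(h,F)$ is constant. We use the notation \eqref{eq:reduce}. The first coordinate determines $h_0^kt^{k-1}$ modulo $(F_0,F_1)$. The second determines $h_0ty_1^{-1}$ modulo $(F_0,F_2)$, and hence also its $k$-th power $c_2^{-1}h_0^kt^{k-1}$. So $h_0^kt^{k-1}$ is a fixed unit modulo $F_0$. By Lemma~\ref{lem:congruence}, the pair $(h,t)$ lies in a set of dimension at most $d_0$, and the fibre has dimension at most $d_0+g$. Therefore
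\begin{equation}\label{eq:Lambda}
\dim\Lambda\le\dim Z+1+d_0+g .
\end{equation}

Let $Z^\sharp$ be the closure of the constructible set of $t\in V$ over which the fibre of $\Lambda\to V$ has dimension at least $d_0+2+g$. By \eqref{eq:Lambda}, $\dim Z^\sharp<\dim Z$. The cone $C_Z$ is stable under $H$, so $\dim(C_Z\cap N_y)$ depends only on $t$. If it is at least $d_0+2$, then the fibre of $\Lambda$ over $t$ has dimension at least $d_0+2+g$, and so $t\in Z^\sharp$. This proves \eqref{eq:kappa}.

We now return to the bilinear form. By Lemma~\ref{lem:stationary}, $\Kl_k$ vanishes outside the group $G=\nu(E^\times(\F_q))$. Let $c$ run over representatives of $R^\times(\F_q)/G$. Let $\balpha^{(c)}$ and $\bbeta^{(c)}$ be the restrictions of the weights to those $s$ and $t$ with $cs\in G$ and $ac^{-1}t\in G$. Then the sum in the theorem is $\sum_cS_c$, where $S_c$ is the same sum with weights $\balpha^{(c)}$ and $\bbeta^{(c)}$.

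Take $c_1=c$ and $c_2=ac^{-1}$. Each $s$ and each $t$ occurring in $S_c$ has exactly $\#H(\F_q)$ preimages in $X(\F_q)$ and $Y(\F_q)$ respectively. Since $\langle x,y\rangle=\langle xy,1\rangle$, Lemma~\ref{lem:stationary} gives
\[
\#H(\F_q)\,q^{g/2}\,|S_c|=\Big|\sum_{x\in X(\F_q)}\sum_{y\in Y(\F_q)}\alpha_{s(x)}\theta(x)\,\beta_{t(y)}\theta(y)\,\psi(\langle x,y\rangle)\Big| .
\]
By Lemma~\ref{lem:norm}, the right side is at most
\[
C_k^r\,q^{\kappa(X,Y)/2}\,\#H(\F_q)\,\|\balpha^{(c)}\|_2\|\bbeta^{(c)}\|_2 .
\]
We insert \eqref{eq:kappa} and sum over $c$ with the Cauchy--Schwarz inequality, which completes the proof.

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:main}
Let $D_1$ and $D_2$ be the products of the monic primes dividing $(s,F)$ and $(t,F)$ respectively. They are coprime, and we split the sum according to their values. Put $D=D_1D_2$, $F_0=F/D$ and $r_0=\deg F_0$.

Kloosterman sums are twisted multiplicative. The local factor at a prime $P\mid D$ is $0$ if $P^2\mid F$ (see \cite[Appendix~A]{Bag}), and otherwise it is a Ramanujan sum equal to $-1$. So we may assume that $(D,F_0)=1$. Then
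\[
K_F(s,at)=\pm K_{F_0}(s,a\ov D^2t)=\pm q^{r_0/2}\Kl_2(a\ov D^2st),
\]
where the sign depends only on $D$, and $\Kl_2$ is taken modulo $F_0$ with trivial characters.

Say $m\ge n$, and write $x^+=\max\{x,0\}$. Modulo $F_0$, the set $\cI_m$ covers an interval of size $q^{\min\{m,r_0\}}$ exactly $q^{(m-r_0)^+}$ times. Collecting the weights in each residue class multiplies $\|\balpha\|_2$ by at most $q^{(m-r_0)^+/2}$, and similarly for $\bbeta$. Also
\[
r_0+\min\{m,r_0\}+(m-r_0)^++(n-r_0)^+=m+\max\{n,r_0\}\le m+r .
\]
So by Theorem~\ref{thm:hyper}, or trivially if $r_0=0$, the pair $(D_1,D_2)$ contributes at most
\[
128^{r_0}q^{(r+m+3)/2+\rho_2r}\|\balpha\|_2\|\bbeta\|_2 .
\]
Finally,
\[
\sum_{D_1,D_2}128^{r_0}\le128^r\prod_{P\mid F}(1+2\cdot128^{-\deg P})\le130^r .
\]

\subsection{Proof of Theorem \ref{thm:fractions}}
Take $E=R$ and $\langle x,y\rangle=\lambda(xy)$. Let $X=U$ and $Y=V$, mapped to $E$ by $s\mapsto a/s$ and $t\mapsto1/t$. The equations $sx=a$ and $ty=1$ show that they are $2$-presentable. By \eqref{eq:dual}, we have $N_s=a^{-1}s^2\cP_{r-m}$ and $N_t=t^2\cP_{r-n}$.

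Let $Z\subseteq U$ be closed and non-empty, so that $\dim C_Z\le\dim Z+1$. For $h\ne0$, the value of $ht^2$ in $R$ determines $D$ in \eqref{eq:reduce}, and it determines the unit $h_0t^2$ modulo $F_0$. Put $d_0=\lfloor1+2\rho_2r\rfloor$. By Lemma~\ref{lem:congruence}, the pairs $(h,t)$ with $h\neq0$ and $ht^2\in C_Z$ form a variety of dimension at most $\dim Z+1+d_0$. Hence $\dim(C_Z\cap N_t)\le d_0+1$ outside a closed set of dimension less than $\dim Z$.

The same argument applies with the variables interchanged. So Lemma~\ref{lem:descent} gives $\kappa(X,Y)\le\max\{m,n\}+3+2\rho_2r$, and the result follows from Lemma~\ref{lem:norm}.

\subsection{Proof of Corollary \ref{cor:hyperbola}}
Put $\alpha_s=\sum_{x\in\mathcal A}e_F(-sx)$ and $\beta_t=\sum_{y\in\mathcal B}e_F(-ty)$. By \eqref{eq:dual}, the number of ways to write a residue $z$ as $x+u$ is $q^{n-r}\sum_{\deg s<r-n}\alpha_se_F(sz)$. Hence
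\[
J=q^{2n-2r}\sum_{\deg s,\deg t<r-n}\alpha_s\beta_tK_F(s,at).
\]
The term $s=t=0$ is the main term. All other terms have $(s,t,F)=1$. We apply Theorem~\ref{thm:main} to them, using $\|\balpha\|_2^2\le q^r\#\mathcal A$ and $\|\bbeta\|_2^2\le q^r\#\mathcal B$.

\subsection{Proof of Theorem \ref{thm:gauss}}
Completing the square gives $G_F(s,at)=G_F(0,at)\,e_F(bs^2\ov t)$ with $b=-\ov{4a}$. We absorb $q^{-r/2}G_F(0,at)$, which has absolute value $1$, into $\beta_t$. After enlarging the shorter interval we may assume that $m=n$.

First consider invertible $s$. Take $E=R$ and $\langle x,y\rangle=\lambda(xy)$. Let $X=V$ and $Y=U$, mapped to $E$ by $t\mapsto b/t$ and $s\mapsto s^2$. The graphs of these maps show that $X$ and $Y$ are $2$-presentable. We have $N_s=s^{-1}\cP_{r-n}$. Let $C$ be the closure of $\{zb/t:z\in\F^\times,\ t\in V\}$. We claim that $\dim(C\cap N_s)\le2$ for every $s\in U$.

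Suppose that $h/s\in C$ with $0\ne h\in\cP_{r-n}$, and fix one of the finitely many values of $D$ in \eqref{eq:reduce}. Since $F$ is square-free, $h/s$ is invertible modulo $F_0$. Among those $x\in R$ that are invertible modulo $F_0$, the condition that $b/x$ lies in $\F t_0+\cP_n$ modulo $F_0$ is closed. It holds for every $x=zb/t$, and so it holds for $x=h/s$. Thus
\[
h_0t\equiv bs/D\pmod{F_0}\qquad\text{for some }t\in\F t_0+\cP_n .
\]
After rescaling $h_0$ and $t$ by inverse constants, $t$ lies in $\cP_n$ or in $t_0+\cP_n$. In each case Lemma~\ref{lem:congruence} confines $h_0$ to a set of dimension at most $1$. Allowing for the constant, we obtain the claim.

Lemma~\ref{lem:transverse} now gives $\kappa(X,Y)\le n+3$. By Lemma~\ref{lem:norm}, the matrix $(e_F(bs^2\ov t))$, with $s$ and $t$ invertible, has norm at most $128^rq^{(n+3)/2}$.

In general we split the sum according to $D=(s,F)$. With $F_0=F/D$ we have $e_F(bs^2\ov t)=e_{F_0}(b\ov Ds^2\ov t)$. We apply the bound just proved modulo $F_0$, collecting the weights and summing over $D$ exactly as in Section~\ref{sec:main}. This completes the proof.

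\appendix

\section{Kloosterman sums to powerful moduli}\label{app:stationary}

The following is the usual stationary phase evaluation, which goes back to Sali\'e. For $k=2$ and trivial characters see \cite[Appendix~A]{Bag}. We use the notation of Section~\ref{sec:hyper}.

\begin{lem}\label{lem:stationary}
Suppose that $p\nmid k$ or that $F$ is square-free. There are a character $\theta$ of $E^\times(\F_q)$ and a number $\omega$ with $|\omega|=1$ such that, for all $u\in R^\times(\F_q)$,
\[
\Kl_k(u)=\omega\,q^{-g/2}\sum_{\substack{x\in E^\times(\F_q)\\\nu(x)=u}}\theta(x)\,\psi(\langle x,1\rangle).
\]
\end{lem}

\begin{proof}
By the Chinese remainder theorem we may work at one prime power $P^e\,\|\,F$ at a time. There is nothing to prove if $e=1$, so let $e\ge2$ and $f=\lfloor e/2\rfloor$. Let $\eta$ be the component of $e_F$ modulo $P^e$. It is non-trivial on the multiples of $P^{e-1}$.

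For $l\ge2$, multiply $x_1$ by $1+P^{e-f}z$ and $x_l$ by $1-P^{e-f}z$. This changes neither the product nor the multiplicative characters. Averaging over $z$ shows that we may restrict the sum to tuples with $x_1\equiv\dots\equiv x_k\pmod{P^f}$. By Hensel's lemma, these are given uniquely by
\[
x_l=\xi(1+P^fz_l),\qquad\xi^k=u,\qquad\prod_l(1+P^fz_l)=1,
\]
with each $z_l$ taken modulo $P^{e-f}$. Here $z_1,\dots,z_{k-1}$ are free and determine $z_k$. Since $3f\ge e$, the last condition gives
\[
x_1+\dots+x_k=k\xi-P^{2f}\xi\,\sigma_2(z),\qquad\sigma_2(z)=\sum_{l<l'}z_lz_{l'}.
\]

If $e$ is even, each $\xi$ therefore contributes $|P|^{(k-1)e/2}(\chi_1\cdots\chi_k)(\xi)\,\eta(k\xi)$, as required.

If $e$ is odd, then $z$ modulo $P$ covers the hyperplane $\sum z_l=0$ exactly $|P|^{(k-1)f}$ times. On this hyperplane the polar form of $\sigma_2$ is $-\sum z_lz_l'$, which is non-degenerate because $p\nmid k$. So the Gauss sum of $-\xi\sigma_2$ has absolute value $|P|^{(k-1)/2}$. For odd $p$ it equals $(\xi/P)^{k-1}$ times its value at $\xi=1$, where $(\cdot/P)$ is the quadratic character. For $p=2$ it is independent of $\xi$, since $\xi$ is a square modulo $P$. In both cases the contribution has the required form.
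\end{proof}

\section{Notation guide}\label{app:guide}

\begin{center}
\begin{tabular}{p{2.3cm}p{9cm}}
\hline
$p$, $\F$ & the characteristic and an algebraic closure of $\F_q$\\
$F$, $r$, $R$ & the modulus, its degree, and $\F[T]/\langle F\rangle$\\
$\cP_j$ & the polynomials over $\F$ of degree less than $j$\\
$\cI_m$, $\cI_n$ & the intervals \eqref{eq:intervals}\\
$U$, $V$ & the corresponding subvarieties of $R^\times$\\
$\rho_k$, $C_k$ & the exponent \eqref{eq:rho} and the constant $2(k+2)^{k+1}$\\
$\kappa(X,Y)$ & the cohomological exponent of two $E$-varieties\\
$N_y$ & the conormal space at $y$\\
$C_Z$ & the closed cone generated by the points lying over $Z$\\
\hline
\end{tabular}
\end{center}

\end{document}
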